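\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ex}{ex}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
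\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newenvironment{claimproof}{\par\noindent\textit{Proof.}\ }{\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}

\title[Wild automorphisms of unramified regular local rings]{Existence and rigidity of wild automorphisms of unramified regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p\geq 5$. In this paper, we prove that $W(k)[[x_1,\ldots,x_n]]$ has a $W(k)$-automorphism of order $p^m$ if and only if $n\geq p^{m-1}(p-3)$. For $n=p-3$, we show that there is only one automorphism of order $p$ up to conjugacy; it comes from the cyclic symmetry of $M_{0,p}$. As applications, we obtain the optimal bound for the codimension of wild fixed loci, and we determine the dimensions in which wild quotient singularities can be quasi-$F$-split.
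\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of odd characteristic $p$ and $W:=W(k)$ its ring of Witt vectors. The group $\mathrm{GL}_n(W)$ has an element of order $p^m$ exactly when $n\geq p^{m-1}(p-1)$; this is the simplest of the bounds of Minkowski type (see \cite{Serre07}). The corresponding nonlinear problem concerns the group
\[
\Aut_W W[[x_1,\ldots,x_n]],
\]
which contains the inertia groups at $k$-points of all faithful finite group actions on connected smooth $W$-schemes of relative dimension $n$. An automorphism of order $p$ need not fix a $W$-point, so the problem cannot be reduced to the linear one. Indeed, the linear bound fails: for $k$ algebraically closed, the Lubin--Tate deformation ring \cite{LT} of height $p-1$ has $p-2$ variables and an automorphism of order $p$.

The case $n=1$ belongs to the lifting problem for wildly ramified covers of curves and has been studied in detail \cite{GM}, \cite{Henrio}, \cite{BM}. For $p\geq 5$, an automorphism of order $p$ of a curve with a fixed point does not lift to $W$; this goes back to Nakajima \cite{Nakajima}, and the local deformation theory is due to Bertin and M\'ezard \cite{BM}. These works rely on the ramification theory of discrete valuation rings, and we know of no published determination of the possible orders for $n\geq2$.

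Our first result solves the problem in every dimension.

\begin{theoremA}\label{intro:order}\textup{(Theorem~\ref{thm:order})}
Let $p\geq5$ and $m\geq1$. The ring $W[[x_1,\ldots,x_n]]$ has a $W$-automorphism of order $p^m$ if and only if
\[
n\geq p^{m-1}(p-3).
\]
\end{theoremA}

For $m=1$ the bound is attained by the moduli space $M_{0,p}$ of $p$ distinct points on $\P^1$, because the cyclic permutation of the points fixes the configuration $\F_p\subset\P^1_k$. Our second result says that there is no other example in this dimension.

\begin{theoremA}\label{intro:rigid}\textup{(Theorem~\ref{thm:rigid})}
Let $p\geq5$. Every $W$-automorphism of order $p$ of $W[[x_1,\ldots,x_{p-3}]]$ is conjugate to the cyclic permutation acting on the completed local ring of $M_{0,p}$ at $\F_p\subset\P^1_k$.
\end{theoremA}

\begin{example}
The Lyness map $(x,y)\mapsto(y,(1+y)/x)$ has order five (see \cite{Coxeter}) and fixes $(3,3)$ modulo $5$. By Theorem~\ref{intro:rigid}, every automorphism of order five of a power series ring in two variables over $\Z_5$ is, in suitable coordinates, the Lyness map on $\Z_5[[x-3,y-3]]$.
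\end{example}

The lower bound in Theorem~\ref{intro:order} comes from a statement on Jordan blocks, which needs the automorphism only modulo $p^2$ and allows any residue field. We call an automorphism of a local ring \emph{inertial} if it is the identity on the residue field.

\begin{theoremA}\label{intro:block}\textup{(Theorem~\ref{thm:block})}
Let $p\geq5$, and let $(A,\m)$ be a Noetherian local ring, flat over $\Z/p^2$, such that $A/pA$ is regular. Let $\sigma$ be an inertial automorphism of $A$ with $\sigma^p=1$ which is not the identity on $A/pA$. Then
\[
(\sigma-1)^{p-3}\neq0\quad\text{on }\m/\m^2.
\]
\end{theoremA}

\noindent
Consequently, on a smooth scheme over $W_2(k)$ of any dimension, a wild fixed locus has codimension at least $p-3$ (Corollary~\ref{cor:codim}). In particular, finite quotients of smooth affine $W$-schemes of relative dimension at most $p-4$ are Cohen--Macaulay, whatever the order of the group (Corollary~\ref{cor:quotient}). For ramified regular local rings we prove a linear bound, which we do not claim to be optimal (Proposition~\ref{prop:ramified}).

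The last result is an application in characteristic $p$, to quasi-$F$-splitting in the sense of Yobuko \cite{Yobuko}.

\begin{theoremA}\label{intro:qfs}\textup{(Theorem~\ref{thm:qfs})}
Let $p\geq5$ and $S:=k[[x_1,\ldots,x_n]]$. There is a finite subgroup $\Gamma\subset\Aut_kS$ of order divisible by $p$, acting freely in codimension one, with $S^\Gamma$ quasi-$F$-split, if and only if $p\leq n+3$.
\end{theoremA}

\noindent
For $n=2$ the condition is $p\leq5$, the range in which rational double points can have wild local fundamental groups \cite{Artin}.

We outline the proofs. The relation $\sigma^p=1$ expresses $p\cdot\log\sigma$, with the truncated logarithm, as $-(\sigma-1)^p$. Since $p$ is a cotangent vector, this is a nontrivial identity in $\m^2/\m^3$. In the main case it produces a binary form with at most four terms and a root of high multiplicity. Such a root has multiplicity at most three, and this accounts for the number $p-3$. When equality holds, the same identity determines $\sigma$ modulo $\m^3$ up to conjugacy. The higher order terms are then removed by a vanishing theorem for the group cohomology of the vector fields on $M_{0,p}$.

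\section{Preliminary}

\subsection{Notation}\label{ss:notation}
The following conventions are in force throughout.
\begin{enumerate}
\item The prime $p$ is at least $5$, except in Proposition~\ref{prop:ramified}. We write $G=\langle\sigma\rangle$ for a cyclic group of order $p$.
\item A regular local ring $(R,\m)$ is \emph{unramified} if $p\in\m\setminus\m^2$.
\item We define $\ell(X)\in\Z[X]$ by $(1+X)^p-1=X^p+p\,\ell(X)$. Its linear term is $X$, and modulo $p$ it is the truncated logarithm $\sum_{0<i<p}(-1)^{i-1}X^i/i$. We set $\ex(X):=\sum_{0\leq i<p}X^i/i!$.
\item For a ring automorphism $\sigma$, we write $\theta$ for the additive map $\sigma-1$. It satisfies
\begin{equation}\label{eq:leibniz}
\theta(ab)=\theta(a)\sigma(b)+a\,\theta(b),
\end{equation}
and the condition $\sigma^p=1$ is equivalent to
\begin{equation}\label{eq:basic}
\theta^p=-p\,\ell(\theta).
\end{equation}
\item Let $k$ be a field of characteristic $p$. All $kG$-modules called $V$ or $V'$ are finite-dimensional. On any $kG$-module we write $T:=\sigma-1$ and $N:=\ell(T)$. Then $N$ is $T$ times a unit of $k[T]/(T^p)$, and $\sigma=\ex(N)$. The Jordan block $k[T]/(T^s)$ is denoted by $J_s$.
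\item We view $\Sym^2V$ as a direct summand of $V\otimes V$ via $xy\mapsto x\otimes y+y\otimes x$.
\end{enumerate}

\subsection{Representations of the cyclic group}
In this subsection, we collect three elementary facts over a field $k$ of characteristic $p$. The first is the usual bound, often attributed to Haj\'os, for the multiplicity of a root of a sparse polynomial.

\begin{lemma}\label{lem:sparse}
Let $F\in k[u,v]$ be a nonzero homogeneous polynomial of degree less than $p$ with at most $r$ terms. Then $(u+v)^r$ does not divide $F$.
\end{lemma}

\begin{proof}
Write $F(u,1)=\sum_ia_iu^{e_i}$ with at most $r$ distinct exponents $0\leq e_i<p$. Suppose that $(u+1)^r$ divides it. Applying $(u\,d/du)^j$ and setting $u=-1$, we get $\sum_ia_i(-1)^{e_i}e_i^j=0$ for $0\leq j<r$. The $e_i$ are distinct in $k$, so all $a_i$ vanish by the Vandermonde determinant.
\end{proof}

\begin{lemma}\label{lem:tensor}
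Let $V$ be a $kG$-module, and set $u:=N\otimes1$ and $v:=1\otimes N$. Then $T=\varepsilon\cdot(u+v)$ on $V\otimes V$, where $\varepsilon\in k[u,v]$ has constant term $1$.
\end{lemma}

\begin{proof}
The operator $T$ is given by $\ex(u)\ex(v)-1\in k[u,v]/(u^p,v^p)$. This element has linear term $u+v$. It is divisible by $u+v$ because $\ex(u)\ex(-u)\equiv1\bmod u^p$.
\end{proof}

The third fact is a special case of the decomposition of symmetric powers by Almkvist and Fossum \cite{AF}. We include a short proof.

\begin{lemma}\label{lem:sym}
Let $x$ be a generator of $V:=J_{p-2}$, and set $B:=\Sym(V)/(\prod_{i=0}^{p-1}\sigma^ix)$.
\begin{enumerate}
\item The $kG$-module $B_j$ is free for every $j\geq3$.
\item The $kG$-module $B_2=\Sym^2V$ is the direct sum of $k$ and a free module.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the two-dimensional kernel of the map $kG\to V$ sending $1$ to $x$. Write $\Sym(kG)=k[e_0,\ldots,e_{p-1}]$ with $e_i=\sigma^i$, and set $B':=\Sym(kG)/(e_0\cdots e_{p-1})$. A monomial fixed by $\sigma$ is a power of $e_0\cdots e_{p-1}$, so $B'_j$ is free for $j\geq1$.

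A basis of $K$ followed by $e_0\cdots e_{p-1}$ is a homogeneous regular sequence in $\Sym(kG)$. Hence this basis is a regular sequence on $B'$, and the Koszul complex
\[
0\to\textstyle\bigwedge^2K\otimes B'_{j-2}\to K\otimes B'_{j-1}\to B'_j\to B_j\to0
\]
is exact. Recall that free $kG$-modules are injective, and that the tensor product of a free module with any module is free. For $j\geq3$ the first three terms are free, so the sequence splits and we obtain (1). For $j=2$ the first term is $k$ and the next two are free. The cokernel of the first map is then $J_{p-1}$ plus a free module, and its cokernel in $B'_2$ is $k$ plus a free module.
\end{proof}

\section{Jordan blocks of wild automorphisms}

In this section, we prove Theorem~\ref{intro:block} and deduce the lower bound in Theorem~\ref{intro:order}.

\subsection{The quadratic obstruction}
We first isolate the linear algebra. The vector $\varpi$ below will be the class of $p$ in the cotangent space.

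\begin{proposition}\label{prop:linear}
Let $k$ be a field of characteristic $p$, $V$ a $kG$-module with $N^{p-3}V=0$, and $\varpi\in V$ a nonzero fixed vector. Let $t\geq1$ and $w\in V$ satisfy
\[
N^{t+1}V\subseteq k\varpi,\qquad N^tw\in k\varpi,\qquad N^{t-1}w\notin k\varpi.
\]
Then $\varpi w\notin T^{p-1-t}\Sym^2V+k\varpi^2$.
\end{proposition}

\begin{proof}
Let $s$ be the least integer with $N^sV=0$, and set $r:=p-1-t$. We have $t\leq s\leq t+2$ and $s\leq p-3$, and therefore
\begin{equation}\label{eq:r}
r\geq s-t+2.
\end{equation}
Suppose that the assertion fails. By Lemma~\ref{lem:tensor},
\begin{equation}\label{eq:membership}
\varpi\otimes w+w\otimes\varpi\in(u+v)^r(V\otimes V)+k\,\varpi\otimes\varpi.
\end{equation}
For a module $V'$ killed by $N^{s'}$ and a linear form $\lambda$ on $V'$, we define
\[
\lambda^\sharp\colon V'\to k[X]/(X^{s'}),\qquad x\mapsto\sum_{i=0}^{s'-1}\lambda(N^ix)X^{s'-1-i}.
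\]
This map turns $N$ into multiplication by $X$. We write $u$ for $X$ on the first tensor factor and $v$ for $X$ on the second.

First, we assume $N^tw\neq0$. Then $s\in\{t+1,t+2\}$, and after rescaling $w$ we have $N^tw=\varpi$. The vectors $w,Nw,\ldots,N^tw$ are linearly independent, so we can choose $\lambda$ with $\lambda(\varpi)=1$ and $\lambda(N^iw)=0$ for $i<t$. Applying $\lambda^\sharp\otimes\lambda^\sharp$, with $s'=s$, to \eqref{eq:membership} gives
\[
u^{s-1}v^{s-1-t}+u^{s-1-t}v^{s-1}\in\bigl((u+v)^r,u^s,v^s\bigr)+k\,u^{s-1}v^{s-1}.
\]
We take homogeneous components of degree $2s-2-t$. The last summand does not contribute, since $t\geq1$. If $s=t+1$, we find that $(u+v)^r$ divides $u^t+v^t$. If $s=t+2$, we find that it divides
\[
u^{s-1}v+uv^{s-1}+au^s+bv^s
\]
for some $a,b\in k$. Both conclusions contradict Lemma~\ref{lem:sparse} and \eqref{eq:r}.

Next, we assume $N^tw=0$. The module $V':=V/k\varpi$ is killed by $N^{t+1}$, and the classes of $w,\ldots,N^{t-1}w$ in $V'$ are linearly independent. Choose a linear form $\mu$ on $V'$ with $\mu(N^{t-1}w)=1$ and $\mu(N^iw)=0$ for $i<t-1$. With $s'=t+1$ we have $\mu^\sharp(w)=v$. Choose also $\lambda$ on $V$ with $\lambda(\varpi)=1$. Applying $\lambda^\sharp\otimes\mu^\sharp$ to the image of \eqref{eq:membership} in $V\otimes V'$ gives
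\[
u^{s-1}v\in\bigl((u+v)^r,u^s,v^{t+1}\bigr).
\]
The ideal $(u^s,v^{t+1})$ contains exactly $s-t+1$ monomials of degree $s$, and $u^{s-1}v$ is not among them. Thus $(u+v)^r$ divides a nonzero form of degree $s$ with at most $s-t+2$ terms. This again contradicts Lemma~\ref{lem:sparse} and \eqref{eq:r}.
\end{proof}

\begin{theorem}\label{thm:block}\textup{(Theorem~\ref{intro:block})}
Let $(A,\m,k)$ be a Noetherian local ring, flat over $\Z/p^2$, such that $A/pA$ is regular. Let $\sigma$ be an inertial automorphism of $A$ with $\sigma^p=1$ which is not the identity on $A/pA$. Then $T^{p-3}\neq0$ on $V:=\m/\m^2$. In particular, $\dim A\geq p-3$.
\end{theorem}

\begin{proof}
We may assume that $A$ is complete. Let $C$ be a Cohen ring of $k$ and $n:=\dim A$. There is a surjection $(C/p^2)[[x_1,\ldots,x_n]]\to A$ which is an isomorphism modulo $p$, and hence an isomorphism by flatness. So the class $\varpi\in V$ of $p$ is nonzero, $\dim_kV=n+1$, and
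\[
\m^2/\m^3=\Sym^2V/k\varpi^2.
\]
Since $\sigma$ is inertial, $V$ is a $kG$-module and $\theta(A)\subseteq\m$. The last assertion of the theorem follows from the first. Suppose that $T^{p-3}V=0$.

\begin{claim}\label{cl:tangent}
We have $\theta(A)\subseteq pA+\m^2$.
\end{claim}
\begin{claimproof}
Let $U\subseteq V$ be spanned by the classes of the elements $\theta(a)$ with $a\in A$. Note that $TV\subseteq U$. Let $t\geq0$ be the least integer with $T^tU\subseteq k\varpi$, so that $t\leq p-3$. We must show $t=0$.

Suppose $t\geq1$. Choose $a\in A$ such that the class $\ol b$ of $b:=\theta(a)$ satisfies $T^{t-1}\ol b\notin k\varpi$. We can write $\theta^{t+1}(a)=pc+q$ with $c\in A$ and $q\in\m^2$. Applying $\theta^{p-1-t}$ and using \eqref{eq:basic}, we obtain
\[
p\bigl(\ell(\theta)(a)+\theta^{p-1-t}(c)\bigr)=-\theta^{p-1-t}(q).
\]
Let $w\in V$ be the class of the element in parentheses. Then
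\[
\varpi w\in T^{p-1-t}\Sym^2V+k\varpi^2.
\]
Since $p-1-t\geq2$, we have $w\in\ol b+TU$. Therefore $T^tw\in k\varpi$ and $T^{t-1}w\notin k\varpi$. Moreover, $T^{t+1}V\subseteq T^tU\subseteq k\varpi$. The same three conditions hold for $N$, which contradicts Proposition~\ref{prop:linear}.
\end{claimproof}

Set $\n:=(x_1,\ldots,x_n)$, with $\n^i:=A$ for $i\leq0$. As $\sigma$ is not the identity modulo $p$, there is a largest $j$ with $\theta(A)\subseteq pA+\n^j$. By Claim~\ref{cl:tangent}, $j\geq2$. The ideals
\[
\Fil^i:=\n^i+p\,\n^{i-j}
\]
form a multiplicative filtration with $\Fil^1=\m$, $p\in\Fil^j$ and $\theta(A)\subseteq\Fil^j$. By \eqref{eq:leibniz} and $\theta(p)=0$, we have $\theta(\Fil^i)\subseteq\Fil^{i+j-1}$ for all $i$.

Choose $b=\theta(a)\notin pA+\n^{j+1}$. By \eqref{eq:basic}, the element $pb$ is an integral linear combination of $\theta^{p-1}(b)$ and of the $p\,\theta^i(b)$ with $i\geq1$. Since $p\geq5$ and $j\geq2$, it follows that
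\[
pb\in\Fil^{j+(p-1)(j-1)}+\Fil^{3j-1}\subseteq\Fil^{2j+1}\subseteq\n^{j+1}.
\]
Hence all coefficients of $b$ in degrees at most $j$ are divisible by $p$. This contradicts the choice of $b$.
\end{proof}

\subsection{Orders and fixed loci}

\begin{corollary}\label{cor:order}
Let $(R,\m)$ be an unramified regular local ring with an inertial automorphism $\sigma$ of order $p^m$, where $m\geq1$. Then $(\sigma-1)^{p^{m-1}(p-3)}\neq0$ on $\m/\m^2$. In particular,
\[
\dim R\geq p^{m-1}(p-3)+1.
\]
\end{corollary}

\begin{proof}
Set $\tau:=\sigma^{p^{m-1}}$ and $\theta:=\tau-1$. Suppose that $\tau$ is the identity modulo $p$, and let $i\geq1$ be maximal with $\theta(R)\subseteq p^iR$. Then \eqref{eq:basic} gives
\[
p\,\theta(R)\subseteq p^{pi}R+p^{2i+1}R\subseteq p^{i+2}R,
\]
contrary to the maximality of $i$. Thus Theorem~\ref{thm:block} applies to $\tau$ acting on $R/p^2R$. Since $\tau-1=(\sigma-1)^{p^{m-1}}$ on $\m/\m^2$, we obtain the first assertion. The second follows because $\sigma-1$ is nilpotent on $\m/\m^2$.
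\end{proof}

In the next two statements, $k$ is a perfect field and $W:=W(k)$.

\begin{corollary}\label{cor:codim}
Let $X$ be a smooth variety over $k$ and $\sigma$ an automorphism of $X$ of order $p$. Assume that the action of $\langle\sigma\rangle$ lifts to a flat lifting of $X$ over $W_2(k)$. Then every component of the fixed locus of $\sigma$ has codimension at least $p-3$ in $X$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:block} to the local ring of the lifting at the generic point of the component.
\end{proof}

\begin{corollary}\label{cor:quotient}
Let $A$ be a domain which is smooth over $W$ of relative dimension at most $p-4$, and let $\Gamma\subset\Aut_WA$ be any finite subgroup. Then the trace map $\Tr\colon A\to A^\Gamma$ is surjective. In particular, $A^\Gamma$ is a direct summand of $A$, it is Cohen--Macaulay, and $A^\Gamma/pA^\Gamma=(A/pA)^\Gamma$.
\end{corollary}

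\begin{proof}
Let $\n$ be a maximal ideal of $A$, with decomposition group $D$ and inertia group $I$. The order of $I$ is invertible in $A/\n$: this is clear if $p\notin\n$, and otherwise it follows from Corollary~\ref{cor:order}. Choose $a\in A$ which lies in all other conjugates of $\n$ and whose image in $A/\n$ has nonzero trace under $D/I$. Then $\Tr(a)\notin\n$. As $\n$ is arbitrary, there is $c\in A$ with $\Tr(c)=1$. The map $a\mapsto\Tr(ca)$ is a retraction onto the invariants, both for $A$ and for $A/pA$. The Cohen--Macaulay property then follows from \cite[Proposition~12]{HE}.
\end{proof}

\subsection{Case of ramified rings}
When $p\in\m^2$, the quadratic obstruction disappears. A weaker bound still follows from the classical argument for ramification breaks (cf.~\cite[IV, \S2]{SerreLF}), applied to a suitable monomial valuation.

\begin{proposition}\label{prop:ramified}
Let $p$ be any prime and $(R,\m)$ a regular local ring of dimension $d$ with $p\in\m^e\setminus\m^{e+1}$ for some $e\geq1$. If $R$ has an inertial automorphism $\sigma$ of order $p^m$ with $m\geq1$, then
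\[
p^{m-1}(p-1)\leq e(2d-1).
\]
\end{proposition}

\begin{proof}
Since $\sigma$ is unipotent on $\m/\m^2$, there is a regular system of parameters $y_0,\ldots,y_{d-1}$ with $\theta(y_i)\in(y_{i+1},\ldots,y_{d-1})+\m^2$. Let $\wt$ be the monomial valuation with $\wt(y_i)=d+i$. Then $\wt(p)\leq e(2d-1)$. Elements of $\m^2$ have weight at least $2d$, so $\wt(\theta y_i)>\wt(y_i)$. By \eqref{eq:leibniz} and $\theta(R)\subseteq\m$, the map $\theta$ increases the weight of every nonzero element.

Set $\theta_i:=\sigma^{p^i}-1$ and $a_i:=\inf_{x\neq0}(\wt(\theta_ix)-\wt(x))$. Then $a_0\geq1$, and $a_i$ is finite exactly for $i<m$. The identity $\theta_{i+1}=\theta_i^p+p\,\ell(\theta_i)$ gives
\[
a_{i+1}\geq\min\{pa_i,\ a_i+\wt(p)\},
\]
and $a_{i+1}=a_i+\wt(p)$ if $(p-1)a_i>\wt(p)$. If the latter inequality held for some $i<m$, it would persist for all larger $i$, and $a_m$ would be finite. Hence $(p-1)a_i\leq\wt(p)$ and $a_{i+1}\geq pa_i$ for all $i<m$. We conclude that $p^{m-1}(p-1)\leq(p-1)a_{m-1}\leq\wt(p)$.
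\end{proof}

\section{The cyclic action on \texorpdfstring{$M_{0,p}$}{M0p}}

In this section, we construct the extremal automorphism and compute the cohomology of its vector fields.

\begin{notation}\label{not:model}
Let $k$ be a perfect field and $W:=W(k)$. Let $M:=M_{0,p}$ be the moduli scheme over $W$ of distinct points $(z_i)_{i\in\Z/p}$ of $\P^1$ up to $\mathrm{PGL}_2$. It is integral, and smooth of relative dimension $p-3$. The group $G$ acts on $M$ and on its universal curve by shifting the labels. The point $o\in M(k)$ given by $z_i=i$ is fixed, since there the shift is induced by a translation of $\P^1_k$. We set
\[
R_0:=\widehat{\cO}_{M,o}\simeq W[[x_1,\ldots,x_{p-3}]],\qquad\cT:=\Der_W(R_0,R_0),
\]
and denote the maximal ideal of $R_0$ by $\m_0$.
\end{notation}

The action on $R_0$ is faithful. Indeed, for a configuration fixed by $G$, the M\"obius transformation sending $z_0,z_1,z_2$ to $z_1,z_2,z_3$ sends $z_3$ to $z_4$. This fails for a general configuration because $p\geq5$.

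\begin{theorem}\label{thm:order}\textup{(Theorem~\ref{intro:order})}
For $m\geq1$, the ring $W[[x_1,\ldots,x_n]]$ has a $W$-automorphism of order $p^m$ if and only if $n\geq p^{m-1}(p-3)$.
\end{theorem}

\begin{proof}
Every $W$-automorphism is inertial, so the condition is necessary by Corollary~\ref{cor:order}. Conversely, set $q:=p^{m-1}$. The completed tensor product of $q$ copies of $R_0$ over $W$ is a power series ring in $q(p-3)$ variables. Its automorphism
\[
a_1\otimes\cdots\otimes a_q\mapsto\sigma(a_q)\otimes a_1\otimes\cdots\otimes a_{q-1}
\]
has $q$-th power $\sigma\otimes\cdots\otimes\sigma$, and hence has order $p^m$. For larger $n$ we add fixed variables.
\end{proof}

The proof of the next result uses Kapranov's birational map from $M_{0,p+1}$ to $\P^{p-2}$ \cite{Kapranov}, which linearizes the action after one more point has been added.

\begin{proposition}\label{prop:vanishing}
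In Notation~\ref{not:model}, we have $H^i(G,\cT)=0$ for all $i>0$.
\end{proposition}

\begin{proof}
Let $\cC\simeq\P^1_{R_0}$ be the universal curve over $R_0$, $\Sigma$ the union of the marked sections, and $\cL$ the relative tangent bundle. We have $H^0(\cC,\cL(-\Sigma))=0$, and the Kodaira--Spencer map is an equivariant isomorphism $\cT\simeq H^1(\cC,\cL(-\Sigma))$.

The scheme $\cC$ is projective over the complete Noetherian local ring $R_0^G$. Since $G$ acts on the closed fiber $\P^1_k$ by translations, the only closed point with nontrivial inertia is $y:=(o,\infty)$. This point is not on $\Sigma$. By Lemma~\ref{lem:localization},
\begin{equation}\label{eq:localize}
H^i(G,\cT)\simeq H^{i+1}_G(\cC,\cL(-\Sigma))\simeq H^{i+1}(G,\widehat{\cL}_y)\qquad(i\gg0).
\end{equation}

We compute the last group in a second way. The complement of the marked sections in the universal curve over $M$ is $M_{0,p+1}$. Call the additional point $z_\infty$, so that $\cL$ is the tangent line at $z_\infty$. The affine line $\P^1\setminus\{z_\infty\}$ is canonically a torsor under $\cL^{-1}$. Therefore the points $z_0,\ldots,z_{p-1}$ define a subbundle
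\[
\cL\hookrightarrow\Lambda\otimes_W\cO,\qquad\Lambda:=W^p/W(1,\ldots,1).
\]
This gives an equivariant open immersion of $M_{0,p+1}$ into the space $P\simeq\P^{p-2}_W$ of lines in $\Lambda$, under which $\cL$ is equivariantly identified with $\cO_P(-1)$.

As $\Lambda/p\Lambda\simeq J_{p-1}$ has a unique eigenline, $y$ is the only closed point of $P$ with nontrivial inertia. All cohomology groups of $\cO_P(-1)$ vanish. A second application of Lemma~\ref{lem:localization} gives
\[
H^{i+1}(G,\widehat{\cL}_y)\simeq H^{i+1}_G(P,\cO_P(-1))=0\qquad(i\gg0).
\]
The assertion follows from \eqref{eq:localize} and the periodicity of the cohomology of a cyclic group.
\end{proof}

\section{Rigidity in the minimal dimension}

In this section, we prove Theorem~\ref{intro:rigid}. We first work modulo $\m^3$ and then lift.

\begin{notation}\label{not:minimal}
We keep Notation~\ref{not:model} and set $n:=p-3$ and $s:=p-2$. Let $R:=W[[x_1,\ldots,x_n]]$, with maximal ideal $\m$, and let $\sigma$ be a $W$-automorphism of $R$ of order $p$. Set $V:=\m/\m^2$, and let $\varpi\in V$ be the class of $p$. By Corollary~\ref{cor:order}, we have $V\simeq J_s$, and so $T^nV=\Ker T=k\varpi$.
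\end{notation}

\subsection{The action modulo \texorpdfstring{$\m^3$}{the third power}}

\begin{definition}
In Notation~\ref{not:minimal}, we call $x\in\m$ \emph{adapted} if its class $\ol x\in V$ satisfies $T^n\ol x=\varpi$. Adapted elements exist, and for each of them $x,\theta x,\ldots,\theta^{n-1}x$ is a system of coordinates of $R$ over $W$.

Let $E:=k[u]/(u^s)$, with $\sigma$ acting by $\ex(u)$. An adapted element defines an isomorphism of $kG$-modules
\[
\iota_x\colon V\to E,\qquad N^i\ol x\mapsto u^i,
\]
which sends $\varpi$ to $u^{s-1}$. We let
\[
F_x\in\Sym^2E\subseteq E\otimes E=k[u,v]/(u^s,v^s)
\]
be the image under $\Sym^2\iota_x$ of the class of $\theta^nx-p$ in $\m^2/\m^3=\Sym^2V$.
\end{definition}

\begin{proposition}\label{prop:jet}
In Notation~\ref{not:minimal}, there is a $G$-equivariant isomorphism of $W$-algebras $R_0/\m_0^3\simeq R/\m^3$.
\end{proposition}

\begin{proof}
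Fix an adapted element $x'$ of $R_0$. It suffices to find an adapted $x\in R$ with $F_x=F_{x'}$. Indeed, the $W$-isomorphism $R_0\to R$ sending $\theta^ix'$ to $\theta^ix$ for $0\leq i<n$ is then equivariant modulo $\m^3$.

Let $x$ be adapted. Since $\theta^3(\theta^nx-p)=\theta^px=-p\,\ell(\theta)x$, we have
\begin{equation}\label{eq:F}
T^3F_x=-(u^{s-1}v+uv^{s-1}).
\end{equation}
The same holds for $x'$. Thus all differences of the elements $F_x$ and $F_{x'}$ lie in
\[
Z:=\Ker(T^3\colon\Sym^2E\to\Sym^2E).
\]

Let $\rho\colon E\otimes E\to k[u]/(u^s)$ be the substitution $v=-u$. Its kernel is $T(E\otimes E)$ by Lemma~\ref{lem:tensor}, so its kernel on the direct summand $\Sym^2E$ is $T\Sym^2E$. By Lemma~\ref{lem:sym}, $\Sym^2E=k\oplus Q$ with $Q$ free, and hence $Z=k\oplus T^{p-3}Q$. It follows that
\begin{equation}\label{eq:Z}
\dim_k\rho(Z)=1,\qquad Z\cap\Ker\rho=T^n\Sym^2E.
\end{equation}

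\begin{claim}\label{cl:gamma}
We have $\rho(F_x)\equiv\gamma u^{s-3}\bmod u^{s-2}$ for some $\gamma\in k^\times$.
\end{claim}
\begin{claimproof}
Let $H:=\varepsilon^3F_x$, with $\varepsilon$ as in Lemma~\ref{lem:tensor}, and let $H_i$ be its homogeneous component of degree $i$. By \eqref{eq:F}, we have $H_i=0$ for $i<s-3$, and in $k[u,v]$
\[
(u+v)^3H_{s-3}=-(u^{s-1}v+uv^{s-1})+au^s+bv^s
\]
for some $a,b\in k$. The right hand side is not divisible by $(u+v)^4$, by Lemma~\ref{lem:sparse}. Hence $H_{s-3}(u,-u)\neq0$. As $\varepsilon$ is a unit, the claim follows.
\end{claimproof}

For $c\in W$ with residue $\ol c$, the element $y:=x+c\,\theta^2x$ is adapted, and
\[
\theta^ny-p=(1+c\,\theta^2)(\theta^nx-p).
\]
Moreover, $\iota_y=h(u)^{-1}\iota_x$, where $h(u):=1+\ol c(\ex(u)-1)^2\equiv1+\ol cu^2\bmod u^3$. Therefore
\[
F_y=h(u)^{-1}h(v)^{-1}(1+\ol c\,T^2)F_x.
\]
By Claim~\ref{cl:gamma}, we obtain
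\[
\rho(F_y)=\rho(F_x)-2\ol c\gamma u^{s-1}.
\]
Since $F_y-F_x\in Z$, the line $\rho(Z)$ is $ku^{s-1}$. We can thus choose $c$ with $\rho(F_y)=\rho(F_{x'})$. By \eqref{eq:Z}, we then have $F_{x'}-F_y=T^n\xi$ for some $\xi\in\Sym^2E$. Let $\eta\in\m^2$ correspond to $\xi$ under $\iota_y$. Then $y+\eta$ is adapted, $\iota_{y+\eta}=\iota_y$, and $F_{y+\eta}=F_y+T^n\xi=F_{x'}$.
\end{proof}

\subsection{Lifting the isomorphism}

\begin{theorem}\label{thm:rigid}\textup{(Theorem~\ref{intro:rigid})}
In Notation~\ref{not:minimal}, there is a $G$-equivariant isomorphism of $W$-algebras $R_0\simeq R$.
\end{theorem}

\begin{proof}
We use the usual obstruction theory. Let $I'\subseteq I\subseteq\m^2$ be $G$-stable ideals of $R$ with $I^2\subseteq I'$, and let $\phi\colon R_0\to R/I$ be an equivariant surjection of $W$-algebras. Since $R_0$ is a power series ring, the lifts of $\phi$ to $R/I'$ form a nonempty torsor under
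\[
\Der_W(R_0,I/I')=\cT\otimes_{R_0}I/I',
\]
and $G$ acts compatibly on this torsor. So an equivariant lift exists whenever $H^1(G,\cT\otimes_{R_0}I/I')=0$. Every lift is surjective because $I\subseteq\m^2$.

Let $x\in R$ be adapted, and set $\nu:=\prod_{i=0}^{p-1}\sigma^ix$. This element is $G$-invariant and lies in $\m^p\setminus\m^{p+1}$.

First, we lift to $R/\nu R$. Set $I_j:=\m^j+\nu R$ for $j\geq3$, so that $I_3=\m^3$. The quotient $I_j/I_{j+1}$ is the module $B_j$ of Lemma~\ref{lem:sym}. Hence
\[
\cT\otimes_{R_0}I_j/I_{j+1}=(\cT/\m_0\cT)\otimes_kB_j
\]
is a free $kG$-module. Starting from Proposition~\ref{prop:jet} and passing to the limit, we obtain an equivariant surjection $\phi\colon R_0\to R/\nu R$.

Choose $x'\in\m_0$ mapping to the class of $x$, and set $\nu':=\prod_i\sigma^ix'$. Then $\phi(\nu')=0$ and $\nu'\in\m_0^p\setminus\m_0^{p+1}$. The local rings $R_0/\nu'R_0$ and $R/\nu R$ have the same Hilbert function, so $\phi$ induces an equivariant isomorphism between them.

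Next, we lift along the ideals $\nu^jR$ for $j\geq1$. As $\nu$ is an invariant nonzero divisor, we have equivariant isomorphisms
\[
\cT\otimes_{R_0}\nu^jR/\nu^{j+1}R\simeq\cT\otimes_{R_0}R/\nu R\simeq\cT/\nu'\cT.
\]
Proposition~\ref{prop:vanishing} and the exact sequence $0\to\cT\xrightarrow{\nu'}\cT\to\cT/\nu'\cT\to0$ give $H^1(G,\cT/\nu'\cT)=0$. In the limit we obtain an equivariant surjection $R_0\to R$. It is an isomorphism, since both rings are domains of the same dimension.
\end{proof}

\section{Case of quasi-\texorpdfstring{$F$}{F}-split quotients}

In this section, we prove Theorem~\ref{intro:qfs}. We write $\mathsf F$ and $\mathsf V$ for the Frobenius and the Verschiebung of Witt vectors, and $a_0$ for the first component of a Witt vector $a$. Following \cite{Yobuko}, an $\F_p$-algebra $B$ is \emph{quasi-$F$-split} if for some $m\geq1$ there is an additive map $\varphi\colon W_m(B)\to B$ with
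\[
\varphi(1)=1,\qquad\varphi(\mathsf F(a)b)=a_0\,\varphi(b)\quad(a,b\in W_m(B)).
\]
For $m=1$, such a map is a Frobenius splitting.

\begin{theorem}\label{thm:qfs}\textup{(Theorem~\ref{intro:qfs})}
Let $k$ be a perfect field and $S:=k[[x_1,\ldots,x_n]]$.
\begin{enumerate}
\item Let $\Gamma\subset\Aut_kS$ be a finite subgroup of order divisible by $p$ which acts freely in codimension one. If $S^\Gamma$ is quasi-$F$-split, then $n\geq p-3$.
\item If $n\geq p-3$, then $G$ has a faithful $k$-linear action on $S$, free in codimension one, such that $S^G$ is Frobenius split.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (1). Let $U'\subseteq\Spec S$ be the free locus and $U:=U'/\Gamma$. Since $U'\to U$ is \'etale, so is $W_m(U')\to W_m(U)$, and the squares formed with Frobenius and with restriction are cartesian \cite[Appendix~A]{LZ}. A quasi-$F$-splitting of $S^\Gamma$ therefore pulls back to a $\Gamma$-equivariant quasi-$F$-splitting of $U'$. The complement of $U'$ has codimension at least two, so by taking global sections we obtain a $\Gamma$-equivariant quasi-$F$-splitting $\varphi\colon W_m(S)\to S$.

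We now use the lifting modulo $p^2$ attached to $\varphi$ by Achinger and Zdanowicz \cite{AZ}. By the formula $a\mathsf V(b)=\mathsf V(\mathsf F(a)b)$, the subgroup $\mathsf V(\Ker\varphi)$ is an ideal of $W_{m+1}(S)$. Let $A$ be the quotient ring. The kernel of $A\to S$ is identified with $S$ by $\mathsf V(b)\mapsto\varphi(b)$. Under this identification, $pa=\mathsf V(\mathsf Fa)$ corresponds to $a_0$. Hence $A/pA=S$, and the annihilator of $p$ in $A$ is $pA$. So $A$ is a Noetherian local ring which is flat over $\Z/p^2$. The action of $\Gamma$ lifts to $A$ by construction. Applying Theorem~\ref{thm:block} to an element of order $p$, we obtain $n\geq p-3$.

For (2), after adding fixed variables we may assume $n=p-3$. We take $S:=R_0/pR_0$, in Notation~\ref{not:model}. By Corollary~\ref{cor:order}, applied to the localizations of $R_0$, the action on $S$ is free in codimension less than $p-3$, and in particular in codimension one.

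The form
\[
\frac{dz_0\wedge\cdots\wedge dz_{p-1}}{\prod_{i\in\Z/p}(z_{i+1}-z_i)}
\]
on the space of configurations is invariant under $\mathrm{PGL}_2$ and under the cyclic shift. Dividing by an invariant volume form of $\mathrm{PGL}_2$, we get the well-known $G$-invariant generator $\omega$ of the canonical bundle of $M_k$ (cf.~\cite{Brown}). Normalize $z_0=\infty$, $z_1=0$, $z_{p-1}=1$, and put $t_i:=z_{i+1}-z_i$ for $1\leq i\leq p-2$. Then $\sum t_i=1$, and after rescaling $\omega$ by a constant,
\[
\omega=\frac{dt_2\wedge\cdots\wedge dt_{p-2}}{t_1\cdots t_{p-2}}=\bigwedge_{i=2}^{p-2}d\log(t_i/t_1).
\]
Thus $\omega$ is fixed by the Cartier operator $\mathsf C$. The map $a\mapsto\mathsf C(a\omega)/\omega$ is then a $G$-equivariant Frobenius splitting of $S$, and it restricts to a Frobenius splitting of $S^G$.
\end{proof}

\appendix
\section{Localization of equivariant cohomology}

In this appendix, we prove the standard localization statement needed for Proposition~\ref{prop:vanishing}. For an equivariant sheaf $\cF$ on a scheme $Y$, we write $H^i_G(Y,\cF)$ for the equivariant cohomology of \cite[Chapter~V]{Tohoku}. It is the abutment of a spectral sequence with $E_2$-terms $H^a(G,H^b(Y,\cF))$.

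\begin{lemma}\label{lem:localization}
Let $Y$ be a projective scheme over a complete Noetherian local ring $B$, with a $B$-linear action of $G$. Assume that $y$ is the only closed point of $Y$ with nontrivial inertia group. For an equivariant coherent sheaf $\cF$ with completed stalk $\widehat{\cF}_y$, we have
\[
H^i_G(Y,\cF)\simeq H^i(G,\widehat{\cF}_y)\qquad(i\gg0).
\]
\end{lemma}

\begin{proof}
Let $\pi\colon Y\to Y/G$ be the quotient map. It is finite, $Y/G$ is proper over $B$, and $y$ is the only point above $\pi(y)$. The group cohomology sheaves $\cH^b:=\cH^b(G,\pi_*\cF)$ are coherent, and there is a spectral sequence
\[
H^a(Y/G,\cH^b)\Rightarrow H^{a+b}_G(Y,\cF).
\]
Let $b>0$. The sheaf $\cH^b$ vanishes where $\pi$ is a $G$-torsor, so its support has no closed point other than $\pi(y)$. The support is therefore contained in any affine neighborhood of $\pi(y)$, and so it is finite over $B$. Hence $\cH^b$ has no higher cohomology, and its module of global sections equals its completed stalk at $\pi(y)$. By the flatness of completion, this stalk is $H^b(G,\widehat{\cF}_y)$. Finally, $H^a(Y/G,\cH^0)=0$ for $a\gg0$, and the assertion follows.
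\end{proof}

\end{document}
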